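\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ghat}{\widehat{\mathfrak{g}}}
\newcommand{\gc}{\check{\mathfrak{g}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\sgn}{\mathrm{sgn}}
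\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spr}{Spr}

\title{\bf Prime ideals of affine vertex algebras and intertwining operators among irreducible modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We classify the prime ideals of the universal affine vertex algebra of any simple Lie algebra at any rational level above the critical level. There are finitely many, and their inclusion order is the closure order on a set of nilpotent orbits in a dual Lie algebra. Each is the annihilator of the irreducible quotient of a generalized Verma module. Two such irreducible modules are joined by a non-zero intertwining operator exactly when they have the same orbit. We also compute the associated varieties of all these modules and of all quotients of the vertex algebra. The former are always irreducible, while a prime quotient can have a reducible variety. Along the way we show that generalized Verma modules have Loewy length at most one more than the number of positive roots.
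\end{abstract}

\section{Introduction}

The ideals of a vertex operator algebra $V$ multiply like those of a commutative ring, and intertwining operators give its modules a tensor product. When $V$ is not simple, two basic problems are therefore to find its prime ideals and to decide which irreducible modules are joined by a non-zero intertwining operator. We consider the universal affine vertex operator algebra $V=V^k(\g)$ of a simple Lie algebra $\g$. Here the first problem is the affine counterpart of the classification of primitive ideals of $U(\g)$ (\cite{D}, \cite{J}, \cite{BV}).

Put $\kappa=k+h^\vee$. If $\kappa\notin\Q_{\geq0}$, then $V$ is simple and its tensor category was constructed by Kazhdan and Lusztig \cite{KL}. For $\g=\mathfrak{sl}_2$ and $k\in\Z_{\geq 0}$, McRae and Yang \cite{MY1} constructed intertwining operators among generalized Verma modules, and among one generalized Verma module and two irreducible modules. Their proof rests on the irreducibility of maximal submodules, and they identify the unknown structure of generalized Verma modules as the obstacle in higher rank. They later described the whole tensor category for $\mathfrak{sl}_2$ \cite{MY2}. In higher rank, work at $\kappa\in\Q_{>0}$ has concentrated on the maximal ideal of $V$ and the simple quotient. Arakawa treated admissible levels \cite{A}, generators of the maximal ideal are determined in \cite{JSW}, the quasi-lisse simple quotients are classified in \cite{ADS}, and Shan, Yan and Zhao related the simple quotient to affine Weyl group cells (\cite{SYZ1}, \cite{SYZ2}).

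This paper treats all prime ideals of $V$, for every $\g$ and every $\kappa\in\Q_{>0}$. Let $L(\lambda)$ be the irreducible quotient of the generalized Verma module $V(\lambda)$. Its highest weight determines a two-sided cell in an affine Weyl group and hence, by Lusztig's bijection, a nilpotent orbit $\Omega(L(\lambda))$ in a dual Lie algebra $\gc$. Our main result, Theorem \ref{main}, says that $\Omega(L(\lambda))\mapsto\Ann L(\lambda)$ is an isomorphism of partially ordered sets
\[
\{\text{nilpotent orbits in }\overline{\Omega}_k\}\ \xrightarrow{\ \sim\ }\ \{\text{prime ideals of }V\},
\]
where $\Omega_k$ is an explicit orbit. In particular, every irreducible smooth module has the same annihilator as some $L(\lambda)$. This is an affine version of Duflo's theorem. Theorem \ref{fusion} solves the second problem:
\[
L(\lambda)\boxtimes L(\mu)\neq0\quad\Longleftrightarrow\quad\Omega(L(\lambda))=\Omega(L(\mu)).
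\]
We then show that free field realizations induce prime ideals from Levi subalgebras by saturating orbits (Theorem \ref{induction}). Finally, we prove an affine version of Joseph's irreducibility theorem: the associated variety of every $L(\lambda)$ is the closure of one explicit Jordan class (Theorem \ref{variety}). For the single module $L(0)$, with $\g$ simply laced, this reduces to the formula proposed in \cite{SYZ1}, \cite{SYZ2}. We do not compute the dimensions of the non-zero spaces of intertwining operators.

The structural input that replaces irreducibility of maximal submodules is a bound on Loewy length; we never assume that $V(\lambda)$ has finite length. We compare annihilators within right cells using the vertex algebraic tensor product, and within left cells using twisting functors. To separate different cells, we show that tensoring with a loop module respects the cell order, by reducing to finite-dimensional reductive subalgebras of $\ghat$.

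The closest earlier results concern tilting modules for quantum groups at roots of unity of large order. Ostrik \cite{O} matched their thick tensor ideals with cells, and Coulembier, Etingof and Ostrik \cite{CEO} relate their prime tensor ideals to nilpotent orbits and Levi subgroups. For the connection between tilting modules and $V$-modules, see \cite{MY2} and \cite{FG}. Our proofs use no quantum groups and need no lower bound on the numerator of $\kappa$. The expectation that cells govern the supports of affine modules is due to Dhillon and F\ae rgeman and to Shan, Yan and Zhao. The reduction to reductive subalgebras is modeled on the use of parahoric restriction for $p$-adic groups \cite{BM}, and Lemma \ref{irregular} builds on the irregular Wakimoto modules of \cite{Fe}.

Section 2 collects the facts on characters and cells that we use, and Section 3 bounds the Loewy length. Sections 4 and 5 deal with tensor products and twisting functors. The main theorems are proved in Section 6. Sections 7 and 8 treat free field realizations and associated varieties, and Section 9 gives examples. One computation of tensor products is postponed to the Appendix.

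\section{Affine Lie algebras and cells}

Let $\g$ have adjoint group $G$, Cartan subalgebra $\h$, Weyl group $W$, and $N$ positive roots with half sum $\rho$. Write $P,Q,P^\vee,Q^\vee$ for the weight, root, coweight and coroot lattices, and $P_+$ for the dominant weights. We identify $\g$ with $\g^*$ and $\h$ with $\h^*$ by the form for which long roots have square length $2$. Let $a(n)$ be the action of $a\otimes t^n\in\ghat$, and put $\ghat_\pm=\g\otimes t^{\pm1}\C[t^{\pm1}]$. Throughout, $\kappa=k+h^\vee=p/u>0$ in lowest terms.

Let $\cO$ be the category of smooth level $k$ modules on which the Sugawara operator $L(0)$ is locally finite, and which lie in the Bernstein--Gelfand--Gelfand category when graded by its generalized eigenvalues. Let $\KL\subset\cO$ consist of the modules that are locally finite over $\g$. A \emph{constituent} is an irreducible subquotient. For $\mu\in\h^*$, let $\Delta_\mu$ be the Verma module of highest weight $\mu-\rho$ and $L_\mu$ its irreducible quotient. For $\lambda\in P_+$, the module $V(\lambda)$ is induced from the irreducible $\g$-module $E_\lambda$ with character $\chi_\lambda$, and $L(\lambda)=L_{\lambda+\rho}$.

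The \emph{numerator} of $Y\in\cO$ is the function $c_Y$ on $\h^*$ defined by
\[
\ch Y=\sum_\mu c_Y(\mu)\ch\Delta_\mu .
\]
Put $c_\mu=c_{L_\mu}$. Order real weights first by increasing norm and then by decreasing $(\mu,\rho)$. Then $c_\mu(\mu)=1$, and every other point of the support of $c_\mu$ comes later. So every function on the lattice $P+\kappa P^\vee$ is uniquely a possibly infinite combination of the $c_\mu$. Spans of numerators will always allow infinite combinations.

The groups $W_a=W\ltimes Q^\vee\subset W_e=W\ltimes P^\vee$ act on $\h^*$, with $\beta\in P^\vee$ translating by $\kappa\beta$, and so they act on functions. For a root $\alpha$, let $u_\alpha$ be the denominator of $2\kappa/(\alpha,\alpha)$. The vectors $u_\alpha\alpha^\vee$ form the root system of a simple Lie algebra $\gc$, with Cartan subalgebra $\h^*$, root lattice $\Lambda$ and adjoint group $\check G$. The integral Weyl group of any $\mu\in P$ is the affine Weyl group $\W=W\ltimes\Lambda$. Let $\W^f$ be the set of shortest representatives of $W\backslash\W$, and let
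\[
b_y=\sum_{x\leq y}P_{x,y}(1)\,x\in\C[\W]
\]
be the Kazhdan--Lusztig basis. Its structure constants are non-negative.

Whenever we write an element of $P$ as $y\xi$, we mean that $\xi$ lies in the closed fundamental alcove of $\W$ and that $y$ is longest in $y\W_\xi$, where $\W_\xi$ is the stabilizer. Then $L_{y\xi}\in\KL$ if and only if $y\in\W^f$. We regard functions on $P$ as linear forms on $\C[P]$.

\begin{thm}[Kashiwara--Tanisaki \cite{KT}]\label{KT}
The elements $t_{y\xi}=|\W_\xi|^{-1}b_ye^\xi$ form a basis of $\C[P]$, and $c_\mu(t_\nu)=\delta_{\mu,\nu}$. For a non-integral weight, the numerator of the irreducible module is given by the same rule applied to its integral Weyl group.
\end{thm}

In particular, each coset in $W_a/\W$ has a representative $g$, namely the one preserving positivity of integral roots, such that $c_{g\mu}=gc_\mu$ for all $\mu\in P$. The theorem also holds for finite-dimensional reductive Lie algebras, where it is the Kazhdan--Lusztig formula.

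Write $z\leq_Ly$, $z\leq_Ry$ or $z\leq_{LR}y$ if $b_z$ occurs in some $b_xb_y$, $b_yb_x$ or $b_xb_yb_{x'}$, respectively. The equivalence classes are the left, right and two-sided cells. Nilpotent orbits are ordered by inclusion of closures. Let $\Spr(\Omega)$ be the Springer representation of an orbit with the trivial local system, normalized to be trivial for the regular orbit, and let $j$ denote truncated induction.

An irreducible $\W$-module $E$ determines a nilpotent orbit $\Omega(E)\subset\gc$ as follows \cite{K}. Choose a weight $s\in\Hom(\Lambda,\C^\times)\subset\check G$ of $E$. The Weyl group of the connected centralizer of $s$ acts on $E_s\otimes\sgn$. The Springer correspondence attaches a nilpotent orbit of this centralizer to any irreducible summand, and $\Omega(E)$ is its $\check G$-saturation.

\begin{thm}[Lusztig \cite{L1}, \cite{L2}; Lusztig--Xi \cite{LX}; Bezrukavnikov \cite{B}]\label{cells}
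There is a surjection $y\mapsto\Omega(y)=\Omega(y^{-1})$ from $\W$ to the set of nilpotent orbits of $\gc$ with the following properties.
\begin{enumerate}
\item[(a)] We have $z\leq_{LR}y$ if and only if $\Omega(z)\leq\Omega(y)$. Thus for a closed union $Z$ of orbits, the $b_y$ with $\Omega(y)\subset Z$ span a two-sided ideal $\I_Z$.
\item[(b)] Every left cell meets $\W^f$, and contains an involution $d$ such that $b_y$ occurs in $b_yb_d$ for all $y$ in the cell. Every two-sided cell meets a finite standard parabolic subgroup.
\item[(c)] An irreducible $\W$-module $E$ is killed by $\I_Z$ if and only if $\Omega(E)\not\subset Z$.
\item[(d)] Let $W'\subset\W$ be the stabilizer of a real point, also viewed as a subgroup of $W$. Let $\tau$ be an irreducible $W'$-module and $\tau_0$ the special representation in its family. Then $j_{W'}^W\tau_0=\Spr(\Omega_\tau)$ for an orbit $\Omega_\tau$, and the central idempotent of $\tau\otimes\sgn$ lies in $\I_{\overline{\Omega}_\tau}$. If $W'$ is standard, its longest element has orbit $\Omega_{\sgn}$.
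\end{enumerate}
\end{thm}

We define $\Omega(L_{y\xi})=\Omega(y)$ and call it the \emph{orbit} of the module. We write $\I_{\leq\Omega}$ and $\I_{\not\geq\Omega}$ when $Z$ is the union of the indicated orbits.

\begin{lemma}\label{kill}
A function $\sum a_\mu c_\mu$ on $P$ is killed by $\I_Z$ if and only if $a_\mu=0$ whenever $\Omega(L_\mu)\subset Z$.
\end{lemma}
\begin{proof}
The ideal $\I_Z$ is stable under $x\mapsto x^{-1}$, so it kills a function exactly when the function vanishes on $\I_Z\C[P]$. This space is spanned by the $t_\mu$ with $\Omega(L_\mu)\subset Z$.
\end{proof}

\section{The Loewy length of generalized Verma modules}

\begin{thm}\label{loewy}
Every $V(\lambda)$ has a filtration with at most $N+1$ successive quotients, each of which is a direct sum of irreducible modules.
\end{thm}

We use the notation of \cite[Section 3]{S}. Thus $h_{y,x}=v^{\ell(x)-\ell(y)}P_{y,x}(v^{-2})$, and
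\[
n_{y,x}=\sum_{z\in W}(-v)^{\ell(z)}h_{zy,x}\in\Z[v]\qquad(y\in\W^f).
\]
This vanishes unless $x\in\W^f$. The antispherical module of the Hecke algebra has a standard basis $N_y$, $y\in\W^f$, and $\sum_yn_{y,x}N_y$ is fixed by the bar involution.

\begin{lemma}\label{degree}
Every $n_{y,x}$ has degree at most $N$.
\end{lemma}
\begin{proof}
Since $\sum n_{y,x}N_y=\sum n_{y,x}(v^{-1})\overline{N_y}$, it suffices to bound by $N$ the degrees of the coefficients of $\overline{N_y}$. For a reduced expression $y=s_1\cdots s_r$ we have $\overline{N_y}=N_1H_{s_1}^{-1}\cdots H_{s_r}^{-1}$, where
\[
N_zH_s^{-1}=\begin{cases}N_{zs}&\text{if }zs<z,\\ N_{zs}+(v-v^{-1})N_z&\text{if }zs>z\text{ and }zs\in\W^f,\\ -v^{-1}N_z&\text{if }zs\notin\W^f.\end{cases}
\]
A term of the expansion is a sequence $1=z_0,\dots,z_r$ with $z_i\in\{z_{i-1}s_i,z_{i-1}\}$. Let $d_i\in W$ be the linear part of $z_i(s_1\cdots s_i)^{-1}$. The $i$th step of the gallery from $1$ to $y$ crosses a wall in the direction of a positive root $\alpha$, so the step from $z_{i-1}$ to $z_{i-1}s_i$ has direction $d_{i-1}\alpha$.

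If $z_i=z_{i-1}s_i$, then $d_i=d_{i-1}$. Otherwise $d_i=d_{i-1}s_\alpha$, and there are two cases. When the factor is $v-v^{-1}$, the root $d_{i-1}\alpha$ is positive, so $\ell(d_i)\geq\ell(d_{i-1})+1$. When the factor is $-v^{-1}$, the root $-d_{i-1}\alpha$ is simple, so $\ell(d_i)=\ell(d_{i-1})-1$. Hence the term has degree at most $\ell(d_r)\leq N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loewy}]
Write $\lambda+\rho=y\xi$, and let $\Pi_x$ be the projective cover of $L_{x\xi}$ in $\cO$. Fiebig \cite{Fi} identifies the deformed projective modules of a non-critical block with intersection cohomology sheaves on a moment graph, whose stalks are computed in \cite{BrM}. On specializing, the algebra $\bigoplus_{x,x'}\Hom(\Pi_x,\Pi_{x'})$ acquires a non-negative grading whose degree zero part is spanned by the identity maps. Moreover $\bigoplus_x\Hom(\Pi_x,\Delta_{y\xi})$ is a graded module over it, whose $x$th summand has Poincar\'e polynomial $h_{y,x}$.

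Inducing the Bernstein--Gelfand--Gelfand resolution of $E_\lambda$ resolves $V(\lambda)$ by the modules $\Delta_{zy\xi}$, $z\in W$. Its differentials have degree one, because $h_{x,x'}=v$ when $x'$ covers $x$. So $\bigoplus_x\Hom(\Pi_x,V(\lambda))$ is graded, with Poincar\'e polynomials $n_{y,x}$. The filtration by degree has semisimple quotients, and Lemma \ref{degree} bounds its length.
\end{proof}

\section{Vertex operator algebras, ideals and tensor products}

The module $V=V(0)$ is a vertex operator algebra. Its weak modules are the smooth level $k$ modules, and its ideals are its $\ghat$-submodules. For an ideal $I$ and a module $Y$, let $IY$ be the span of all $v_ny$ with $v\in I$ and $y\in Y$. Then $IJ=JI$ and $(IJ)Y=I(JY)$; see \cite[Section 4.5]{LL}. Let $\Ann Y$ be the largest ideal killing $Y$. A proper ideal $\fp$ is \emph{prime} if $IJ\subset\fp$ implies $I\subset\fp$ or $J\subset\fp$. The annihilator of an irreducible module is prime.

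We write $Y'$ for the contragredient of $Y\in\KL$. Since ideals are stable under $L(0)$ and $L(1)$, we have $\Ann Y'=\Ann Y$. We use the skew-symmetry and adjunction of intertwining operators from \cite{FHL} freely.

The finitely generated modules in $\KL$ are the $C_1$-cofinite grading-restricted generalized $V$-modules. By Huang's theorem \cite{H}, they form a braided monoidal category with unit $V$. For $Y\in\KL$, the space $\Hom(A\boxtimes X,Y)$ is the space of logarithmic intertwining operators of type $\binom{Y}{A\;X}$. This holds even when $Y$ is not finitely generated, because the image of such an operator is $C_1$-cofinite \cite{M}.

A \emph{standard filtration} is a finite filtration whose quotients are generalized Verma modules. A module with a standard filtration has a class in
\[
\mathcal A=\C[P]/\langle e^{w\mu}-\sgn(w)e^\mu: w\in W,\ \mu\in P\rangle,\qquad [V(\lambda)]=e^{\lambda+\rho},
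\]
where the brackets denote linear span. We prove the following in the Appendix; compare \cite{KL} for negative $\kappa$.

\begin{prop}\label{flags}
If $A$ and $X$ have standard filtrations, then so does $A\boxtimes X$, and $[A\boxtimes V(\lambda)]=\chi_\lambda[A]$. The functor $A\boxtimes-$ preserves short exact sequences of modules with standard filtrations.
\end{prop}

Since $\kappa>0$, each $L_\mu\in\KL$ has a projective cover $R_\mu$ in $\KL$. It has a standard filtration whose multiplicities are given by reciprocity \cite{RW}. So by Theorem \ref{KT}, the image of $t_\mu$ in $\mathcal A$ is $[R_\mu]$ if $L_\mu\in\KL$, and is zero otherwise. A module with a standard filtration has a finite resolution by finite sums of the $R_\mu$, in which all kernels have standard filtrations.

For an ideal $I$, let $\mathcal A_I\subset\mathcal A$ be the span of the $[R_\mu]$ with $IL_\mu\neq0$.

\begin{prop}\label{stable}
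The subspace $\mathcal A_I$ is stable under multiplication by $\C[P]^W$.
\end{prop}
\begin{proof}
Suppose $IL_\mu\neq0$, so that $IR_\mu=R_\mu$. Choose a finitely generated projective module $R$ and a map $\varphi:R\to I\subset V$ such that $\varphi\boxtimes1:R\boxtimes R_\mu\to R_\mu$ is surjective. This surjection splits. Put $X=R_\mu\boxtimes V(\lambda)$. By associativity, $\varphi\boxtimes1:R\boxtimes X\to X$ is also a split surjection.

Let $L\in\KL$ be irreducible with $IL=0$. The maps
\[
\Ext^i(X,L)\longrightarrow\Ext^i(R\boxtimes X,L)
\]
are then injective. We claim that they are zero. Take a finite projective resolution $X_\bullet\to X$. By Proposition \ref{flags}, $R\boxtimes X_\bullet\to R\boxtimes X$ is exact. Hence a lift of $\varphi\boxtimes1$ to projective resolutions can be chosen to factor through $R\boxtimes X_\bullet\to X_\bullet$. The image of this last map lies in $IX_\bullet$, which every homomorphism to $L$ kills. This proves the claim.

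So $\Ext^i(X,L)=0$ for all $i$. The alternating sum of these dimensions is the coefficient of the projective cover of $L$ in $[X]=\chi_\lambda[R_\mu]$. Therefore $[X]\in\mathcal A_I$.
\end{proof}

\begin{prop}\label{right}
If $y'\in\W^f$ and $y'\leq_Ry$, then $\Ann L_{y'\eta}\subset\Ann L_{y\xi}$.
\end{prop}
\begin{proof}
For $z$ longest in $\W_\xi z\W_\eta$, let $\theta_z:\C[\W\xi]\to\C[\W\eta]$ be the $\W$-linear map with $\theta_z(e^\xi)=t_{z\eta}$. These maps form a basis of the space of $\W$-linear maps, and their matrices in the basis $t_\mu$ are non-negative. Extended by zero on the other orbits, they act on $\mathcal A$. We show by induction on $|z\eta-\xi|$ that they preserve each $\mathcal A_I$.

If $r$ is a reflection with $rx<x$, then $|rx\eta-\xi|\leq|x\eta-\xi|$, with equality only if $r$ fixes $\xi$ or $x\eta$. Hence $t_{z\eta}$ is the sum of the $e^\mu$ with $\mu\in\W_\xi z\eta$, plus terms strictly closer to $\xi$.

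Let $m\in\C[P]^W$ be the orbit sum of $z\eta-\xi$. Multiplication by $m$ commutes with $\W$. Its component from $\C[\W\xi]$ to $\C[\W\eta]$ is therefore
\[
\sum_{z'\eta-\xi\in W(z\eta-\xi)}\theta_{z'}
\]
plus a combination of maps of smaller distance. By Proposition \ref{stable} and induction, the displayed sum preserves $\mathcal A_I$. Its terms have non-negative matrices and $\mathcal A_I$ is spanned by basis vectors, so each term preserves $\mathcal A_I$.

Now $y'\leq_Ry$ implies $y\in\W^f$, and $b_{y'}$ occurs in some $b_yb_x$. Multiply $b_x$ on the left and right by the sums of the elements of $\W_\xi$ and $\W_\eta$. By positivity, we find that $t_{y'\eta}$ occurs in some $\theta_z(t_{y\xi})$. Thus $IL_{y\xi}\neq0$ implies $IL_{y'\eta}\neq0$.
\end{proof}

\section{Twisting functors and loop modules}

We recall Arkhipov's twisting functors \cite{Ar}. Let $s$ be a simple reflection of $W_a$, with Chevalley generators $e,f\in\ghat$. Ore localization $Y\mapsto Y_f$ at the powers of $f$ is exact on all $\ghat$-modules. Let $\bar Y$ be the image of $Y$ in $Y_f$. Define $T_sY$ to be $Y_f/\bar Y$, twisted by the automorphism $\exp(\ad e)\exp(-\ad f)\exp(\ad e)$.

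\begin{lemma}\label{twist}
Let $Y\in\cO$ have weights in $P+\kappa P^\vee$. Then $T_sY$ lies in $\cO$, has numerator $sc_{\bar Y}$, and is killed by $\Ann Y$. If $Y$ is irreducible, then either $\bar Y=Y$, or $f$ acts locally nilpotently on $Y$ and $sc_Y=-c_Y$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the root of $e$. As $f$ is injective on $\bar Y$, we have $\ch\bar Y=\chi/(1-e^{-\alpha})$ with $\chi=\ch(\bar Y/f\bar Y)$. Then $\ch T_sY=s(\chi)e^{-\alpha}/(1-e^{-\alpha})$, which gives the numerator. Since $\kappa>0$, the highest weights of the $\Delta_\mu$ with $\mu\in P+\kappa P^\vee$ lie below finitely many weights, so $T_sY\in\cO$.

The modes of an ideal span a space on which $\ad f$ acts locally nilpotently. If $v\in\Ann Y$, then commuting a large power $f^m$ to the right shows that $f^mv_nf^{-r}y=0$. So $\Ann Y$ kills the smooth module $Y_f$. The twist is the composite of an element of $G$ and a spectral flow. Both preserve annihilators, because ideals are stable under $G$ and under the operators $a(n)$, $n\geq0$, that implement spectral flow \cite{Li}. The last assertion holds because the $f$-torsion is a submodule.
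\end{proof}

For an ideal $I$, let $\E(I)$ be the span of the $c_\mu$ with $\mu\in P+\kappa P^\vee$ and $IL_\mu=0$.

\begin{cor}\label{left}
The space $\E(I)$ is stable under $W_e$. If $z\leq_Ly$, then $\Ann L_{z\xi}\subset\Ann L_{y\xi}$.
\end{cor}
\begin{proof}
Lemma \ref{twist} gives stability under $W_a$. Elements of length zero in $W_e$ act by twists of the same kind that preserve $\cO$. If $b_z$ occurs in $b_xb_y$, then $c_{y\xi}$ occurs in $b_{x^{-1}}c_{z\xi}$, which gives the second assertion.
\end{proof}

\begin{thm}\label{loop}
Let $Y\in\cO$ have weights in $P$, and let $E$ be an integrable $\ghat$-module of level $0$. If all constituents of $Y$ have orbit $\geq\Omega$, then so does every irreducible subquotient of $Y\otimes E$ that lies in $\cO$.
\end{thm}
\begin{proof}
Put $\I=\I_{\not\geq\Omega}$. For $g\in W_a$, let $\mathcal C_g$ consist of the $Y\in\cO$ with weights in $gP$ and $\I g^{-1}c_Y=0$. This class depends only on $g\W$. It is closed under subquotients by Theorem \ref{KT} and Lemma \ref{kill}. Let $\mathcal S_g$ be the set of irreducible modules in $\cO$ that are subquotients of $Y\otimes E$ for some $Y\in\mathcal C_g$ and some integrable $E$ of level $0$. Let $\F_g$ be the span of their numerators.

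\emph{Step 1: $s\F_g\subset\F_{sg}$ for each simple reflection $s$ of $W_a$.} Let $L\in\mathcal S_g$ be a subquotient of $Y\otimes E$. If $f$ is locally nilpotent on $L$, then $s$ is integral for $gP$. In this case $sg\W=g\W$ and $sc_L=-c_L$.

Otherwise $sc_L$ is the numerator of $T_sL$. Let $L_1$ be a constituent of $T_sL$, and let $L_2$ be the corresponding subquotient of $L_f/L$. Since $f$ is locally nilpotent on $E$, we have $(Y\otimes E)_f=Y_f\otimes E$. So $L_2$ is a subquotient of $(Y_f/\bar Y)\otimes E$ or of $\bar Y\otimes E$. In the first case $L_1\in\mathcal S_{sg}$, because $T_sY\in\mathcal C_{sg}$. In the second case both $e$ and $f$ are locally nilpotent on $L_2$. Then $s$ is integral and $L_1\cong L_2\in\mathcal S_g=\mathcal S_{sg}$.

It follows that $\F_g=g\F_1$ and that $\F_1$ is $\W$-stable.

\emph{Step 2: $\I\cap\C[W']$ kills $\F_1$ for each finite standard parabolic subgroup $W'\subset\W$.} Choose a point with stabilizer $W'$ in $\W$, and choose $g\in W_a$ moving it into the closed fundamental alcove of $W_a$. The stabilizer of the new point in $W_a$ is the Weyl group of a finite-dimensional standard Levi subalgebra $\fm\subset\ghat$. The integral Weyl group of $\fm$ for weights in $gP$ is $gW'g^{-1}$. Put $\mathcal J=g(\I\cap\C[W'])g^{-1}$. This ideal is spanned by a union of two-sided cells, and it is unchanged by an inner change of simple reflections.

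Consider the modules in category $\cO$ for $\fm$ with weights in $gP$ whose numerators are killed by $\mathcal J$. This class is closed under subquotients and extensions, by the finite version of Lemma \ref{kill}. It is closed under tensoring with finite-dimensional $\fm$-submodules of $E$, since that multiplies numerators by a Weyl group invariant.

A module $Y\in\cO$ is a direct sum of finite-length $\fm$-modules. The ratio of the Weyl denominators of $\ghat$ and $\fm$ is an invertible series invariant under the Weyl group of $\fm$. So $\mathcal Jc_Y=0$ if and only if all $\fm$-constituents of $Y$ lie in our class. Each $\fm$-constituent of a module in $\mathcal S_g$ is a subquotient of some $Y_1\otimes E_1$, with $Y_1\subset Y$ of finite length and $E_1\subset E$ finite-dimensional. Hence $\mathcal J\F_g=0$.

\emph{Step 3.} Suppose that $L_{y\xi}\in\mathcal S_1$ and $\Omega(y)\not\geq\Omega$. By Theorem \ref{cells}(b), the two-sided cell of $y$ contains an element $z$ of some $W'$. Then $b_y$ occurs in some $b_xb_zb_{x'}$, so $c_{y\xi}(b_xb_zb_{x'}e^\xi)>0$. Thus $b_{z^{-1}}$ does not kill $b_{x^{-1}}c_{y\xi}\in\F_1$, contradicting Step 2.
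\end{proof}

\begin{cor}\label{image}
If all constituents of $Y\in\KL$ have orbit $\geq\Omega$, then so do all constituents of the image of any logarithmic intertwining operator $\mathcal Y$ of type $\binom{X}{V(\lambda)\;Y}$ with $X\in\KL$.
\end{cor}
\begin{proof}
For $w\in E_\lambda$ we have $[a(n),\mathcal Y(w,z)]=z^n\mathcal Y(aw,z)$. By the iterate formula, the coefficients of the series $\mathcal Y(w,z)y$ with $w\in E_\lambda$ span the image. So the image is a quotient of $Y\otimes E$, where $E$ is a direct sum of copies of the loop module $E_\lambda\otimes\C[t^{\pm1}]$.
\end{proof}

\section{The main theorems on prime ideals and intertwining operators}

Let $\W_\rho$ be the stabilizer of $\rho$ in $\W$. Define the orbit $\Omega_k$ by $\Spr(\Omega_k)=j_{\W_\rho}^W\sgn$.

\begin{thm}\label{main}
Let $\g$ be any simple Lie algebra and let $k+h^\vee\in\Q_{>0}$.
\begin{enumerate}
\item[(a)] For $\mu,\nu\in P$, we have $\Ann L_\mu\subset\Ann L_\nu$ if and only if $\Omega(L_\mu)\leq\Omega(L_\nu)$.
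\item[(b)] The orbits of the modules $L(\lambda)$ are exactly the $\Omega\leq\Omega_k$. Their annihilators $\fp_\Omega$ are all the prime ideals of $V$.
\item[(c)] If $J$ is the intersection of the prime ideals containing an ideal $I$, then $J^{N+1}\subset I$.
\item[(d)] The algebra $V/\fp_\Omega$ has a smallest non-zero ideal $S_\Omega$, which is an irreducible module of orbit $\Omega$. For every irreducible $M\in\KL$ of orbit $\Omega$ there are surjections
\[
M'\boxtimes M\longrightarrow(V/\fp_\Omega)'\longrightarrow S_\Omega .
\]
\end{enumerate}
\end{thm}
\begin{proof}
(a) By Theorem \ref{cells}(b) and Corollary \ref{left}, each $L_\mu$ has the same orbit and annihilator as a module in $\KL$. So we may assume that both modules lie in $\KL$. Write $\mu=y'\eta$ and $\nu=y\xi$. If $\Omega(y')\leq\Omega(y)$, then $y'\leq_Rz\leq_Ly$ for some $z$, which is necessarily longest in $z\W_\xi$. Proposition \ref{right} and Corollary \ref{left} give
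\[
\Ann L_{y'\eta}\subset\Ann L_{z\xi}\subset\Ann L_{y\xi}.
\]

Conversely, let $M=L_\mu$ have orbit $\Omega$ and annihilator $\fp$. The action of $V/\fp$ on $M$ yields an intertwining operator of type $\binom{(V/\fp)'}{M'\;M}$, which is surjective because the action is faithful. By Corollary \ref{image}, all constituents of $(V/\fp)'$ have orbit $\geq\Omega$. The Chevalley involution of $\g$ carries $M$ to $M'$, so it preserves $\fp$. Hence
\begin{equation}\label{samechar}
\ch(V/\fp)'=\ch V/\fp,
\end{equation}
and all constituents of $V/\fp$ have orbit $\geq\Omega$. If $\fp$ kills $L_\nu$, skew-symmetry gives a surjective intertwining operator of type $\binom{L_\nu}{L_\nu\;V/\fp}$. Corollary \ref{image} now gives $\Omega(L_\nu)\geq\Omega$.

(b), (d) Let $w_\xi$ be the longest element of $\W_\xi$. An element $y$ is longest in $y\W_\xi$ exactly when $y\leq_Lw_\xi$. Suppose $b_x$ occurs in $b_{x_1}b_{w_\xi}b_{x_2}$. Choose $d$ in the right cell of $x$ such that $b_x$ occurs in $b_db_x$. Then some $b_y$ occurring in $b_db_{x_1}b_{w_\xi}$ satisfies $x\leq_Ry\leq_Rd$. So the orbits of the $L_{y\xi}$ are exactly those $\leq\Omega(w_\xi)$. Since $\Ann L(0)$ is the unique maximal ideal, (a) shows that $L(0)$ has the largest orbit of all. That orbit is therefore $\Omega(w_\xi)$ for $\xi\in\W\rho$, which equals $\Omega_k$ by Theorem \ref{cells}(d).

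Let $\fp$ be any prime ideal. By Theorem \ref{loewy}, $V/\fp$ has an irreducible submodule $S$. Primeness gives $\Ann S=\fp$, so $\fp=\fp_\Omega$ for $\Omega=\Omega(S)$. Every non-zero ideal $I$ of $V/\fp$ contains $IS=S$. In particular $S$ is stable under the Chevalley involution, so $S\cong S'$ is a quotient of $(V/\fp)'$. The other surjection was obtained in (a).

(c) The ideal $J$ kills every constituent of $V/I$. Apply Theorem \ref{loewy}.
\end{proof}

\begin{thm}\label{fusion}
For irreducible $M_1,M_2\in\KL$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\Omega(M_1)=\Omega(M_2)$.
\item[(b)] $M_1\boxtimes M_2\neq0$.
\item[(c)] There is a non-zero intertwining operator of type $\binom{M_2}{L(\lambda)\;M_1}$ for some $\lambda$.
\item[(d)] There is a non-zero intertwining operator of type $\binom{M_2}{V(\lambda)\;M_1}$ for some $\lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
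Contragredient modules have the same annihilator and so the same orbit. We may therefore replace (b) by the condition $M_1\boxtimes M_2'\neq0$.

If both orbits equal $\Omega$, then $M_2'=S_\Omega M_2'$ is a quotient of $S_\Omega\boxtimes M_2'$. By Theorem \ref{main}(d), it is a quotient of $M_1'\boxtimes(M_1\boxtimes M_2')$, so $M_1\boxtimes M_2'\neq0$. If this finitely generated module is non-zero, it has an irreducible quotient $L(\lambda)'$, and the symmetries of intertwining operators give (c). Clearly (c) implies (d). Finally, Corollary \ref{image} applied to an operator as in (d) and to its adjoint gives $\Omega(M_2)\geq\Omega(M_1)$ and $\Omega(M_1')\geq\Omega(M_2')$.
\end{proof}

\section{Free field realizations of the prime quotients}

Let $\fl\subset\g$ be a standard Levi subalgebra with center $\fz$, and let $\check\fl\subset\gc$ and $\W_\fl\subset\W$ correspond to it. Let $V_\fl$ be the affine vertex algebra of $\fl$ whose shifted level is the restriction of $\kappa(\cdot,\cdot)$. It is the tensor product of a simple Heisenberg algebra with affine vertex algebras of the kind treated above.

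Ideals of $V_\fl$ come from the product of the affine factors. That product has finite Loewy length, and its constituents are tensor products of irreducible modules. So the prime ideals $\fp_{\Omega_\fl}$ of $V_\fl$ are sums of primes of the factors, and they are indexed by orbits $\Omega_\fl\subset\check\fl$. Every ideal contains a product of primes that contain it. The smallest non-zero ideal $S_{\Omega_\fl}$ of a prime quotient is the tensor product of those of the factors.

Let $U$ be the unipotent radical of the standard parabolic subgroup with Levi subalgebra $\fl$. Let $F$ be the $\beta\gamma$ vertex algebra of $U$, with fields $\beta_\alpha(z)=\sum\beta_\alpha(n)z^{-n-1}$ and $\gamma_\alpha(z)=\sum\gamma_\alpha(n)z^{-n}$. The parabolic Wakimoto realization \cite[Chapter 6]{Fr} is a conformal homomorphism
\begin{equation}\label{wak}
\pi:V\to B=F\otimes V_\fl,\qquad
a(z)\mapsto\sum :\!p^a_\alpha(\gamma)\beta_\alpha\!:+\sum r^a_i(\gamma)a_i+\sum q^a_\alpha(\gamma)\partial\gamma_\alpha .
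\end{equation}
Here the $a_i$ form a basis of $\fl$ and the coefficients are polynomials. The first two sums are the components of the moment map $U\times\mathfrak u_-\times\fl\to\g$, $(g,y,x)\mapsto\mathrm{Ad}(g)(y+x)$, where $\mathfrak u_-$ is the opposite nilradical.

The ideals of $B$ are the $F\otimes J$ with $J$ an ideal of $V_\fl$. Put $\Ind J=\pi^{-1}(F\otimes J)$. Then $(\Ind J)(\Ind J')\subset\Ind(JJ')$.

\begin{thm}\label{induction}
If $\fp_{\Omega_\fl}$ is a prime ideal of $V_\fl$ and $\Omega=\check G\cdot\Omega_\fl$, then $\Omega\leq\Omega_k$ and $\Ind\fp_{\Omega_\fl}=\fp_\Omega$.
\end{thm}
\begin{proof}
Let $K_\mu$ be the irreducible $\widehat\fl$-module of highest weight $\mu-\rho$. The module $F\otimes K_\mu$ lies in $\cO$ and has annihilator $\Ind\Ann K_\mu$, which is unchanged when $\mu$ is translated by $\fz$. Its numerator is the numerator $c^\fl_\mu$ of $K_\mu$.

\emph{Step 1: a test function.} Choose $y\xi\in P$, with $y\in\W_\fl$ in the cell of $\Omega_\fl$, and let $d$ be the involution in the left cell of $y$. By positivity, $b_d$ is not nilpotent in $\C[\W_\fl]/\I_{\not\geq\Omega_\fl}$. This algebra is finite over a finitely generated central subalgebra, so its Jacobson radical is nilpotent. Hence it has an irreducible module $E$ with $b_dE\neq0$. Then $\Omega(E)=\Omega_\fl$, and $E$ has a non-zero vector fixed by the stabilizer of $\xi$.

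So some function $c$ supported on $\W_\fl\xi$ generates a copy of $E$. Write $c=\sum a_\mu c_\mu^\fl$. By Lemma \ref{kill}, all $K_\mu$ with $a_\mu\neq0$ have orbit $\geq\Omega_\fl$, and at least one has orbit $\Omega_\fl$.

\emph{Step 2: as a function on $P$, $c$ is killed by $\I_{\not\geq\Omega}$ but not by $\I_{\leq\Omega}$.} Put $\Lambda_0=\Lambda\cap\fz$. For a character $z$ of $\Lambda_0$, let $E_z$ be the $\W$-module induced from the module $E\otimes z$ of the finite-index subgroup $\W_\fl\times\Lambda_0$. It is semisimple, and each irreducible summand contains $E\otimes z$. For $z$ outside a proper closed subset, no root outside $\check\fl$ is trivial on a character of $\Lambda$ extending a weight of $E\otimes z$. For such $z$, every summand has orbit $\Omega$ by definition.

The module $\Ind_{\W_\fl}^\W E$ is free over $\C[\Lambda_0]$ with specializations $E_z$, so it is killed by $\I_{\not\geq\Omega}$. The same holds for its quotient $\C[\W]c$. Suppose $\I_{\leq\Omega}$ also killed this quotient. Then all its irreducible quotients would come from the exceptional $z$, and its support over $\C[\Lambda]$ would have dimension less than $\dim\fz$. This is impossible, since the $\Lambda_0$-translates of $c$ have disjoint supports and so span a free $\C[\Lambda_0]$-module.

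\emph{Step 3.} By Step 1, $c\in\E(\Ind\fp_{\Omega_\fl})$. By Step 2, $\Ind\fp_{\Omega_\fl}$ therefore kills an irreducible module of orbit $\Omega$. Thus $\Omega\leq\Omega_k$ and $\Ind\fp_{\Omega_\fl}\subset\fp_\Omega$.

For the other inclusion, it suffices to show that $\fp_\Omega$ kills $F\otimes K_\mu$ whenever $a_\mu\neq0$. Suppose not. Remove from $c$ the terms for which this holds, and let $\mu$ be an earliest remaining index. Step 2 also applies to the translates of $c$ by $\nu\in P\cap\fz$, so all these translates of the remainder lie in $\E(\fp_\Omega)$. Translation by $\nu$ preserves our ordering on $\W_\fl\xi$. Hence $\fp_\Omega$ kills $L_{\mu+\nu}$.

The highest weights of $V/\fp_\Omega$-modules form a Zariski closed set \cite{FZ}, so the same is true for every $\nu\in\fz$. For very general $\nu$, the integral Weyl group of $\mu+\nu$ is $\W_\fl$. Theorem \ref{KT} then shows that $L_{\mu+\nu}$ and $F\otimes K_{\mu+\nu}$ have the same character, so they are isomorphic. Therefore $\fp_\Omega$ kills $F\otimes K_\mu$, a contradiction.
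\end{proof}

We also need $B$-modules outside $\cO$. For $x\in\g$, call a vector $m$ \emph{$x$-coherent} if $a(n)m=\delta_{n,1}(x,a)m$ for all $a\in\g$ and $n\geq1$. Use the same definition for $\fl$. In a $B$-module, require also that $\beta_\alpha(n)m=0$ for $n\geq1$ and $\gamma_\alpha(n)m=0$ for $n\geq0$.

\begin{lemma}\label{irregular}
Let $x\in\fl$ be such that $\ad x$ is invertible on $\g/\fl$. The universal $B$-module $\mathcal M$ generated by an $x$-coherent vector is, through $\pi$, the universal $V$-module generated by an $x$-coherent vector. Every $V$-submodule of $\mathcal M$ is a $B$-submodule.
\end{lemma}
\begin{proof}
Put $\tilde a(n)=a(n)-\delta_{n,1}(x,a)$. Give $\tilde a(n)$, $\beta_\alpha(n)$ and $\gamma_\alpha(n-1)$ the degree $\frac23-n$. The modes of negative degree are exactly those required to kill the generator. A commutator of two modes has degree at least $\frac13$ less than the sum of their degrees. So $\mathcal M$ has a filtration by degree, with finite-dimensional pieces and a Poincar\'e--Birkhoff--Witt basis. In particular, a given vector is killed by all monomials of sufficiently negative degree.

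By \eqref{wak}, for $a\in\g$ the operator $\tilde a(n)$ is a linear combination of $B$-modes of degree $\frac23-n$, plus a locally finite sum of monomials of degree at most $\frac13-n$. The linear part is dual to the differential of the moment map at $(1,0,x)$, which is invertible by hypothesis. Hence a $B$-monomial of degree $\delta$ equals a combination of $\ghat$-monomials of degree $\delta$, plus $B$-monomials of degree at most $\delta-\frac13$.

Fix $m\in\mathcal M$. By induction on $\delta$, the result of applying a $B$-monomial of degree $\delta$ to $m$ is a combination of $\ghat$-monomials of degree at most $\delta$ applied to $m$. This proves the last assertion. The generator of $\mathcal M$ is $x$-coherent for $\ghat$ by degree, and the resulting map from the universal $V$-module is surjective on each filtered piece. Corresponding pieces have equal dimension, so the map is an isomorphism.
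\end{proof}

\section{Associated varieties of irreducible modules}

For finitely generated $Y\in\KL$, the \emph{associated variety} $X_Y\subset\g$ is the support of the $\C[\g]$-module $Y/(\g\otimes t^{-2}\C[t^{-1}])Y$. It is closed, conic and $G$-stable. Equivalently, $x\in X_Y$ when the full dual $Y^*$, with the contragredient action, contains a non-zero $x$-coherent vector. Such a vector generates a smooth module killed by $\Ann Y$.

If $v\in V$ has weight $n$, its mode that lowers weights by $n$ acts on an $x$-coherent vector as the value at $x$ of the class of $v$ in $\C[\g]$. So $x\in X_{V/I}$ exactly when some $V/I$-module has a non-zero $x$-coherent vector. Also $X_{V/IJ}=X_{V/I}\cup X_{V/J}$. The same statements hold for $V_\fl$.

Let $\Omega$ be the saturation of a distinguished orbit $\Omega_\fl$ in a Levi subalgebra $\check\fl$, and let $\check h\in\h^*$ be the neutral element of an $\mathfrak{sl}_2$-triple for $\Omega_\fl$. Let $W_0\subset W_1$ be generated by the reflections in the roots $\alpha$ of $\fl$ for which $(\check h/2,\alpha^\vee)$ is zero or an integer, respectively. Put
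\[
\sigma=j_{W_0}^{W_1}\sgn,\qquad\tau=\sigma\otimes\sgn.
\]
The representation $\sigma$ is special, and so is $\tau$. Indeed, tensoring with $\sgn$ preserves specialness except for one representation of $E_7$, with $b$-value $11$, and two of $E_8$, with $b$-values $11$ and $26$. An exception would force $\check\fl$ to have type $E_7$ or $E_8$, with $W_0$ having $11$, $12$ or $26$ reflections. For distinguished orbits of these types, that number is at most $10$ or equals $16$; see \cite{C}.

Let $D_\fl(\Omega_\fl)\subset\fl$ be the nilpotent orbit whose Springer representation is $j_{W_1}^{W_\fl}\tau$. It is dense in the variety of the maximal ideal of $U(\fl)$ with infinitesimal character $\check h/2$ \cite{BV}, so it is the covering dual of $\Omega_\fl$ in the sense of \cite{GLLS}. Let $D(\Omega)\subset\g$ be the induced orbit, which has Springer representation $j_{W_1}^W\tau$. Put
\[
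\Sigma(\Omega)=\overline{G\cdot(\fz+D_\fl(\Omega_\fl))}.
\]
This is the closure of a Jordan class, and its nilpotent elements form $\overline{D(\Omega)}$; see \cite[Section 2.4]{SYZ2}.

\begin{thm}\label{variety}
If $M\in\KL$ is irreducible of orbit $\Omega$, then $X_M=\Sigma(\Omega)$. In particular $X_M$ is irreducible, and it lies in the nilpotent cone if and only if $\Omega$ is distinguished. For every ideal $I$,
\[
X_{V/I}=\bigcup_{\fp_\Omega\supset I}\Sigma(\Omega).
\]
\end{thm}

We begin with nilpotent elements. Let $\{e,h,f\}$ be an $\mathfrak{sl}_2$-triple in $\g$ with $h\in\h$. Arakawa \cite{A} proved that Drinfeld--Sokolov reduction $H_f$ is exact on $\KL$, and that for finitely generated $Y$ we have $H_f(Y)\neq0$ if and only if $f\in X_Y$. Resolving $Y$ by modules filtered by generalized Verma modules shows that the character of $H_f(Y)$ is a fixed non-zero series times
\begin{equation}\label{DS}
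\sum_{\lambda\in P_+}c_Y(\lambda+\rho)\,q^{|\lambda+\rho|^2/2\kappa}\chi_\lambda(q^{-h/2}z).
\end{equation}
Here $z$ ranges over any subtorus of the maximal torus that centralizes the triple. The series converges coefficientwise because $\kappa>0$. Thus the nilpotent elements of $X_Y$ depend only on $\ch Y$.

\begin{lemma}\label{same}
If $M\in\KL$ is irreducible of orbit $\Omega$, then $X_{S_\Omega}\subset X_M\subset X_{V/\fp_\Omega}$, and these three varieties have the same nilpotent elements.
\end{lemma}
\begin{proof}
We claim that $X_Y\subset X_M$ whenever there is a surjective intertwining operator $\mathcal Y$ of type $\binom{Y}{V(\lambda)\;M}$. Put $a_n=a(-n)-\delta_{n,1}(x,a)$ for $n\geq1$, and let $\psi\in Y^*$ vanish on every $a_nY$. For $w\in E_\lambda$ and $m\in M$, put $\langle w,m\rangle=\psi(\mathcal Y(w,z)m)$. The commutator formula gives
\[
\langle w,a_nm\rangle=-z^{-n}\langle aw,m\rangle .
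\]
So the $\C[z^{-1}]$-module $R$ spanned by these series is finitely generated. It is torsion-free because the series are lower truncated. If $x\notin X_M$, the vectors $a_nm$ span $M$, so $R=z^{-1}R$. Then $R=0$ and $\psi=0$, which proves the claim.

By Theorem \ref{main}(d), we get $X_{S_\Omega}\subset X_{(V/\fp_\Omega)'}\subset X_M\subset X_{V/\fp_\Omega}$. By \eqref{samechar}, the last three varieties have the same nilpotent elements. This applies in particular to $M=S_\Omega$.
\end{proof}

\begin{lemma}\label{finite}
Let $L=L_\mu$, with $\mu$ real, be killed by an ideal $I$. If $\OO\subset\g$ is a nilpotent orbit and $\Spr(\OO)$ occurs in $\C[W]c_L$, then $\OO\subset X_{V/I}$.
\end{lemma}
\begin{proof}
The ratio of the affine and finite Weyl denominators is $W$-invariant. So $\Spr(\OO)$ occurs in the $W$-module generated by the numerator of some irreducible $\g$-subquotient $K$ of $L$. This $K$ is a subquotient of the tensor product of the lowest weight space of $L$ with a finite-dimensional module. That space is a module for the Zhu algebra of $V/I$, so the associated variety $\overline{\OO}_K$ of $\Ann_{U(\g)}K$ lies in $X_{V/I}$.

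The integral Weyl group $W'$ of $K$ is a point stabilizer in $W\ltimes Q$. Apply Theorem \ref{cells} to this affine Weyl group, whose orbits lie in $\g$. By \cite{J} and \cite{BV}, every irreducible summand $\tau'$ of the $W'$-module generated by the numerator of $K$ satisfies $\Omega_{\tau'}\leq\OO_K$. One such $\tau'$ occurs in $\Spr(\OO)$. Parts (c) and (d), applied to the irreducible module $\Spr(\OO)\otimes\sgn$ of $W\ltimes Q$, give $\OO\leq\Omega_{\tau'}$.
\end{proof}

\begin{prop}\label{lower}
If $M\in\KL$ is irreducible of orbit $\Omega$, then $\Sigma(\Omega)\subset X_M$.
\end{prop}
\begin{proof}
\emph{Step 1: $\Omega$ is distinguished and $\kappa$ is large.} Then $\rho$ has trivial stabilizer in $W_e$. The $\W$-module $E=\Spr(\Omega)\otimes\sgn$ has orbit $\Omega$ and embeds in the space of functions on $\W\rho$. By Lemma \ref{kill}, its image lies in $\E(\fp_\Omega)$. By Corollary \ref{left}, $\E(\fp_\Omega)$ then contains
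\[
\Ind_\W^{W_e}E\cong E\otimes\C[P^\vee/\Lambda].
\]
Distinguished orbits are even, so $e^{\pi i\check h}$ is a character of $P^\vee/\Lambda$. Its stabilizer in $W$ is $W_1$, so the displayed module contains $\Ind_{W_1}^W(E|_{W_1})$. Since $\Spr(\Omega)=j_{W_0}^W\sgn$ contains $\sigma$, the restriction $E|_{W_1}$ contains $\tau$. Hence $\Spr(D(\Omega))$ occurs in $\E(\fp_\Omega)$. Lemmas \ref{finite} and \ref{same} give $D(\Omega)\subset X_M$.

\emph{Step 2: $\Omega$ is distinguished and $\kappa$ is arbitrary.} Let $Y$ be the ordinary tensor product of $M$ with the integrable vacuum module of a large level $m$. It is a direct sum of modules in $\KL$ at level $k+m$, with shifted gradings, and $\W$ is unchanged. As a formal character, the numerator of $Y$ is that of $M$ times an invertible $W_a$-invariant series. So it is not killed by $\I_{\leq\Omega}$, and $Y$ has a constituent $M_1$ of orbit $\leq\Omega$.

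Let $f\in D(\Omega)$. Step 1, Theorem \ref{main}(a) and Lemma \ref{same} give $f\in X_{M_1}$, so $H_f(Y)\neq0$. By \eqref{DS}, the character of $H_f(Y)$ is a multiple of that of $H_f(M)$. Hence $f\in X_M$.

\emph{Step 3: the general case.} Take $\fl$ and a distinguished $\Omega_\fl$ as in the definition of $\Sigma(\Omega)$. Assume for the moment that $\Omega_\fl$ indexes a prime ideal of $V_\fl$. Let $J\subset V_\fl$ be the preimage of $S_{\Omega_\fl}$. It contains a product of primes strictly larger than $\fp_{\Omega_\fl}$. Their orbits have saturations strictly larger than $\Omega$, because the orbits of the Levi subgroup in $\Omega\cap\check\fl$ are its connected components. By Theorem \ref{induction} and primeness, $\Ind J$ strictly contains $\fp_\Omega$. So $\pi$ embeds $S_\Omega$ in the irreducible $B$-module $F\otimes S_{\Omega_\fl}$.

Let $x=s+n$, with $s$ generic in $\fz$ and $n\in D_\fl(\Omega_\fl)$. By Step 2 for the simple factors of $\fl$, there is a non-zero $x$-coherent functional $\psi$ on $F\otimes S_{\Omega_\fl}$. The $B$-module generated by $\psi$ separates points, and it equals $U(\ghat)\psi$ by Lemma \ref{irregular}. So $\psi$ does not vanish on the $\ghat$-submodule $S_\Omega$. Thus $x\in X_{S_\Omega}\subset X_M$, and $\Sigma(\Omega)\subset X_M$.

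The assumption on $\Omega_\fl$ holds when $\kappa$ is large, since then all orbits occur. Lemma \ref{occurs} below proves it in general, using only that case.
\end{proof}

If we start from $\gc$ at a level with denominator $u$, the integer attached to the root $u_\alpha\alpha^\vee$ is again $u_\alpha$, and the dual algebra is $\g$. So there is also a map $\check D$ from orbits of $\g$ to orbits of $\gc$.

\begin{prop}\label{nilpotent}
We have $\OO\leq D(\Omega)$ if and only if $\Omega\leq\check D(\OO)$. If $M\in\KL$ is irreducible of orbit $\Omega$, every nilpotent orbit $\OO\subset X_M$ satisfies these conditions.
\end{prop}
\begin{proof}
Let $\OO\subset X_M$. Choose a triple $\{e,h,f\}$ for $\OO$ that is distinguished in a Levi subalgebra with center $\fz$. Let $W_0,W_1,\sigma,\tau$ be the data defining $\check D(\OO)$, and let $\varpi$ be the product of the positive roots of $W_0$, so that the $W_1$-translates of $\varpi$ span $\sigma$. The series \eqref{DS} is non-zero, with $z\in\exp\fz$. Multiply by the Weyl denominator and differentiate by $\varpi$ before specializing. This gives
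\[
\sum_{\mu\in P}c_M(\mu)\,\varpi(\mu-\kappa h/2)\,q^{|\mu-\kappa h/2|^2/2\kappa}z^\mu\neq0 .
\]
The pointwise stabilizer $W'\subset\W$ of $\kappa h/2+\fz$ maps isomorphically onto $W_1$ and preserves the last two factors. So $\sigma=\tau\otimes\sgn$ occurs in $\C[W']c_M$. Theorem \ref{cells}(d) and Lemma \ref{kill} give $\Omega\leq\Omega_\tau=\check D(\OO)$.

Now take $\kappa$ large with denominator $u$. Proposition \ref{lower} and the previous paragraph show that $\OO\leq D(\Omega)$ implies $\Omega\leq\check D(\OO)$. Exchanging $\g$ and $\gc$ gives the converse. The maps $D$ and $\check D$ depend only on $u$, so the proposition follows.
\end{proof}

\begin{lemma}\label{occurs}
Let $\Omega$ be the saturation of a distinguished orbit $\Omega_\fl$, with neutral element $\check h$. Then $\Omega\leq\Omega_k$ if and only if $(\check h/2,\alpha)\notin\kappa\Z\setminus\{0\}$ for every root $\alpha$ of $\fl$. In particular, if $\Omega\leq\Omega_k$, then $\Omega_\fl$ indexes a prime ideal of $V_\fl$.
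\end{lemma}
\begin{proof}
Let $p_\alpha$ be the numerator of $2\kappa/(\alpha,\alpha)$. Consider $\gc$ at a level whose denominator is the largest $p_\alpha$. The integer attached to its root $u_\alpha\alpha^\vee$ is then $p_\alpha$. So its dual has the roots $\kappa\alpha^\vee$, and it is the Langlands dual of $\g$.

The regular orbit of this dual algebra has neutral element $2\rho/\kappa$. For this orbit, $W_0$ is trivial and $W_1$ is generated by the roots with $(\rho,\alpha^\vee)\in p_\alpha\Z$. Thus $W_1$ is the image of $\W_\rho$, and the dual of the regular orbit is $\Omega_k$. By the first assertion of Proposition \ref{nilpotent}, $\Omega\leq\Omega_k$ exactly when the dual of $\Omega$ at this level is regular. That happens exactly when the groups $W_0$ and $W_1$ for $\Omega$ coincide, which is the stated condition. The condition is the same for $\g$ and for $\fl$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variety}]
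Both inclusions $\supset$ follow from Proposition \ref{lower} and Lemma \ref{same}. For the others, let $x=s+n$ be a Jordan decomposition. After conjugation, the centralizer $\fl$ of $s$ is standard.

Let $Y$ be a $V$-module generated by a non-zero $x$-coherent vector. By Lemma \ref{irregular}, it is a $B$-module. Write its annihilator as $F\otimes J$, so that $\Ann Y=\Ind J$ and $x\in X_{V_\fl/J}$. Then $x\in X_{V_\fl/\fp_{\Omega_\fl}}$ for some prime $\fp_{\Omega_\fl}$ minimal over $J$. Lemma \ref{same} and Proposition \ref{nilpotent}, applied to the simple factors of $\fl$, show that $n$ lies in the closure of the dual of $\Omega_\fl$. Put $\Omega_1=\check G\cdot\Omega_\fl$. A distinguished pair for $\Omega_\fl$ is also one for $\Omega_1$, so
\[
x\in\Sigma(\Omega_1),\qquad\Ann Y\subset\Ind\fp_{\Omega_\fl}=\fp_{\Omega_1}.
\]
This proves the formula for $X_{V/I}$.

If $x\in X_M$, take $Y\subset M^*$. Since $M$ is irreducible, every non-zero submodule of $Y$ has annihilator $\fp_\Omega$. By minimality of $\fp_{\Omega_\fl}$, there is an ideal $J'\not\subset\fp_{\Omega_\fl}$ with $\fp_{\Omega_\fl}^rJ'\subset J$ for some $r$. The submodule $J'Y$ is non-zero and is killed by $\fp_{\Omega_1}^r$. Hence $\fp_{\Omega_1}\subset\fp_\Omega$, so $\Omega_1=\Omega$ and $x\in\Sigma(\Omega)$.
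\end{proof}

\section{Examples and counterexamples}

\begin{exam}
Let $\g=\mathfrak{sl}_2$ and $p\geq2$. The module $L(r)$ has the regular orbit for $r\leq p-2$ and the zero orbit for $r\geq p-1$. So a non-zero intertwining operator of type $\binom{L(r)}{V(n)\;L(q)}$ exists for some $n$ exactly when $q$ and $r$ lie in the same one of these two ranges. Theorem \ref{loewy} says that the maximal submodule of $V(r)$ is semisimple. Both statements agree with \cite{MY1}.
\end{exam}

\begin{exam}
Let $\g=\mathfrak{sl}_n$. By Lemma \ref{occurs}, the prime ideals of $V$ correspond to the partitions of $n$ with parts at most $p$, ordered by dominance. If $M$ has partition $(n_1,\dots,n_r)$, then $X_M=\overline{G\cdot(\fz+x)}$. Here $\fz$ is the center of the block diagonal subalgebra with blocks of sizes $n_i$. On the $i$th block, $x$ is nilpotent of Jordan type $(u,\dots,u,m_i)$ with $0\leq m_i<u$.
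\end{exam}

Joseph's theorem \cite{J} says that every primitive quotient of $U(\g)$ has an irreducible variety. The next example shows that in the affine case one must use the module itself.

\begin{exam}
Let $\g=\mathfrak{sl}_4$ and $k=-1$, so that $p=3$ and $u=1$. There are four prime ideals,
\[
0=\fp_{(1,1,1,1)}\subset\fp_{(2,1,1)}\subset\fp_{(2,2)}\subset\fp_{(3,1)}.
\]
The variety of $V/\fp_{(2,2)}$ is
\[
\overline{G\cdot\C\,\mathrm{diag}(1,1,-1,-1)}\ \cup\ \overline{G\cdot\C\,\mathrm{diag}(1,1,1,-3)}.
\]
Comparing eigenvalues shows that neither set contains the other. Every irreducible module in $\KL$ with annihilator $\fp_{(2,2)}$ has only the first set as its variety.
\end{exam}

\section{Appendix: Proof of Proposition \ref{flags}}

For $Y\in\KL$, evaluation at $1$ identifies intertwining operators of type $\binom{Y'}{A\;X}$ with linear forms on $A\otimes X\otimes Y$ that are invariant under $\g\otimes\C[t^{\pm1},(t-1)^{-1}]$. This Lie algebra acts through its expansions at $1$, $0$ and $\infty$; see \cite{HLZ} and \cite[Chapter 9]{FB}. Let $\mathfrak a$ be its sub-Lie algebra of functions vanishing at $\infty$. For any $C\in\KL$, put $C_0=C/\ghat_-C$.

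Let $Y$ be induced from a finite-dimensional graded $\g[t]$-module $T$. Over the global Lie algebra, $Y$ is induced from the $(\g\oplus\mathfrak a)$-module $T$. Hence
\[
\Hom(A\boxtimes X,Y')\cong\Hom_{\g\oplus\mathfrak a}(A\otimes X,T^*).
\]
If $A$ and $X$ are generalized Verma modules, the Poincar\'e--Birkhoff--Witt theorem shows that $A\otimes X$ is the $(\g\oplus\mathfrak a)$-module induced from the $\g$-module $A_0\otimes X_0$. Such induced modules are projective among modules that are locally finite over $\g$. So the same description holds when $A$ and $X$ have standard filtrations. With $C=A\boxtimes X$, we obtain
\[
\dim\Hom_{\g\oplus\ghat_-}(C,T^*)=\dim\Hom(C,Y')=\dim\Hom_\g(A_0\otimes X_0,T^*),
\]
where $T^*$ can be any finite-dimensional graded $(\g\oplus\ghat_-)$-module.

Taking $\ghat_-$ to act trivially gives $C_0\cong A_0\otimes X_0$. Choose a graded surjection of $(\g\oplus\ghat_-)$-modules $\widetilde C=U(\ghat_-)\otimes C_0\to C$. By the dimension formula, every homomorphism $\widetilde C\to T^*$ factors through $C$. Taking for $T^*$ the quotients of $\widetilde C$ by its parts of high degree shows that $\widetilde C\cong C$.

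Thus $C$ is free over $U(\ghat_-)$. Its lowest weight space generates a direct sum of generalized Verma modules, with a quotient that is again free. By induction $C$ has a standard filtration, whose multiplicities are those of the $\g$-module $A_0\otimes X_0$. Brauer's tensor product rule then gives $[A\boxtimes V(\lambda)]=\chi_\lambda[A]$. Finally, $A\boxtimes-$ is right exact by its universal property, and comparing characters shows that it preserves short exact sequences of modules with standard filtrations.\qed

\begin{thebibliography}{GLLS}\small

\bibitem[ADS]{ADS} D. Adamovi\'c, X. Dai and K. Sun, Classification of quasi-lisse simple affine vertex algebras, arXiv:2611.12723.

\bibitem[A]{A} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, \emph{Int. Math. Res. Not.} (2015), 11605--11666.

\bibitem[Ar]{Ar} S. Arkhipov, Semi-infinite cohomology of associative algebras and bar duality, \emph{Int. Math. Res. Not.} (1997), 833--863.

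\bibitem[BM]{BM} D. Barbasch and A. Moy, Local character expansions, \emph{Ann. Sci. \'Ecole Norm. Sup.} 30 (1997), 553--567.

\bibitem[BV]{BV} D. Barbasch and D. Vogan, Unipotent representations of complex semisimple groups, \emph{Ann. of Math.} 121 (1985), 41--110.

\bibitem[B]{B} R. Bezrukavnikov, Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group, \emph{Israel J. Math.} 170 (2009), 185--206.

\bibitem[BrM]{BrM} T. Braden and R. MacPherson, From moment graphs to intersection cohomology, \emph{Math. Ann.} 321 (2001), 533--551.

\bibitem[C]{C} R. Carter, \emph{Finite Groups of Lie Type}, Wiley, 1985.

\bibitem[CEO]{CEO} K. Coulembier, P. Etingof and V. Ostrik, Tensor ideals of abelian type and quantum groups, preprint, 2025.

\bibitem[D]{D} M. Duflo, Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple, \emph{Ann. of Math.} 105 (1977), 107--120.

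\bibitem[Fe]{Fe} R. Fedorov, Irregular Wakimoto modules and the Casimir connection, \emph{Selecta Math.} 16 (2010), 241--266.

\bibitem[Fi]{Fi} P. Fiebig, Sheaves on moment graphs and a localization of Verma flags, \emph{Adv. Math.} 217 (2008), 683--712.

\bibitem[FG]{FG} J. Flake and J. Gruber, Monoidal Ringel duality and monoidal highest weight envelopes, arXiv:2512.19558.

\bibitem[Fr]{Fr} E. Frenkel, \emph{Langlands Correspondence for Loop Groups}, Cambridge Univ. Press, 2007.

\bibitem[FB]{FB} E. Frenkel and D. Ben-Zvi, \emph{Vertex Algebras and Algebraic Curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, \emph{Mem. Amer. Math. Soc.} 104 (1993).

\bibitem[FZ]{FZ} I. Frenkel and Y. Zhu, Vertex operator algebras associated to representations of affine and Virasoro algebras, \emph{Duke Math. J.} 66 (1992), 123--168.

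\bibitem[GLLS]{GLLS} F. Gao, B. Liu, C.-H. Lo and F. Shahidi, Covering Barbasch--Vogan duality and wavefront sets of genuine representations, preprint, 2025.

\bibitem[H]{H} Y.-Z. Huang, $C_1$-cofiniteness and vertex algebraic tensor categories, preprint, 2025.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory, III: Intertwining maps and tensor product bifunctors, arXiv:1012.4197.

\bibitem[JSW]{JSW} C. Jiang, J. Song and T. Wu, Maximal ideals of universal affine vertex algebras, arXiv:2612.10317.

\bibitem[J]{J} A. Joseph, On the associated variety of a primitive ideal, \emph{J. Algebra} 93 (1985), 509--523.

\bibitem[KT]{KT} M. Kashiwara and T. Tanisaki, Characters of irreducible modules with non-critical highest weights over affine Lie algebras, in \emph{Representations and Quantizations}, China Higher Education Press, 2000, 275--296.

\bibitem[K]{K} S.-I. Kato, A realization of irreducible representations of affine Weyl groups, \emph{Indag. Math.} 45 (1983), 193--201.

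\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising from affine Lie algebras, I--IV, \emph{J. Amer. Math. Soc.} 6 (1993) and 7 (1994).

\bibitem[LL]{LL} J. Lepowsky and H. Li, \emph{Introduction to Vertex Operator Algebras and Their Representations}, Birkh\"auser, 2004.

\bibitem[Li]{Li} H. Li, The physics superselection principle in vertex operator algebra theory, \emph{J. Algebra} 196 (1997), 436--457.

\bibitem[L1]{L1} G. Lusztig, Cells in affine Weyl groups, I, \emph{Adv. Stud. Pure Math.} 6 (1985); II, \emph{J. Algebra} 109 (1987); III and IV, \emph{J. Fac. Sci. Univ. Tokyo} 34 (1987) and 36 (1989).

\bibitem[L2]{L2} G. Lusztig, Unipotent classes and special Weyl group representations, \emph{J. Algebra} 321 (2009), 3418--3449.

\bibitem[LX]{LX} G. Lusztig and N. Xi, Canonical left cells in affine Weyl groups, \emph{Adv. Math.} 72 (1988), 284--288.

\bibitem[MY1]{MY1} R. McRae and J. Yang, Vertex algebraic intertwining operators among generalized Verma modules for $\widehat{\mathfrak{sl}(2,\C)}$, arXiv:1510.05457.

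\bibitem[MY2]{MY2} R. McRae and J. Yang, The non-semisimple Kazhdan--Lusztig category for affine $\mathfrak{sl}_2$ at admissible levels, arXiv:2312.01088.

\bibitem[M]{M} M. Miyamoto, $C_1$-cofiniteness and fusion products for vertex operator algebras, in \emph{Conformal Field Theories and Tensor Categories}, Springer, 2014, 271--279.

\bibitem[O]{O} V. Ostrik, Tensor ideals in the category of tilting modules, \emph{Transform. Groups} 2 (1997), 279--287.

\bibitem[RW]{RW} A. Rocha-Caridi and N. Wallach, Projective modules over graded Lie algebras, I, \emph{Math. Z.} 180 (1982), 151--177.

\bibitem[SYZ1]{SYZ1} P. Shan, W. Yan and Q. Zhao, Cyclotomic level maps and associated varieties of simple affine vertex algebras, arXiv:2507.09254.

\bibitem[SYZ2]{SYZ2} P. Shan, W. Yan and Q. Zhao, Associated varieties of simple affine vertex algebras at rational levels, arXiv:2606.08990.

\bibitem[S]{S} W. Soergel, Kazhdan--Lusztig polynomials and a combinatoric for tilting modules, \emph{Represent. Theory} 1 (1997), 83--114.

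\end{thebibliography}
\end{document}
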